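# Shortest paths in critical percolation via the O(n) gasket on random maps

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the chemical distance exponent of critical site percolation on the triangular lattice is at least $17/16$. The previous lower bound was $1+\epsilon$ for an unspecified $\epsilon>0$, and the numerical value is $1.1308$. The proof starts from the gasket of the dense $O(n)$ model on random maps, whose graph distances are Brownian around each large face. We transport these distances to a conformal loop ensemble $\mathrm{CLE}_\kappa$ drawn on Liouville quantum gravity, and then average over the gravitational field. For every $\kappa\in(4,8)$, this gives the lower bound $1/2+3\kappa/32$ for the exponent of chains of loop arcs. As $\kappa\to8$ the bound tends to $5/4$, the exact exponent of the uniform spanning tree.

## 1. Introduction and main results

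### 1.1. General introduction

A major reason for studying statistical models on random planar maps is that they give access, through the KPZ relation [1], to exponents on regular lattices. For the $O(n)$ loop model, this yields the dimensions of loops, clusters and their multiple points [2]. The *chemical distance exponent* has remained out of reach. It governs the length of the shortest open path across a large box in critical percolation. The problem goes back to Kesten and Zhang [3] and appears in Schramm's list [4].

On random maps, the corresponding question has an exact answer. Borot, Bouttier and Guitter [5] showed that the *gasket* of a critical $O(n)$ configuration, the part lying outside all loops, is a bipartite map with large faces of the kind studied by Le Gall and Miermont [6]. Distances in such a map are coded by a labeled mobile [7], and they scale as the square root of the lengths of the loops. This does not determine the flat exponent. The KPZ relation applies to sets that are independent of the random geometry, and a geodesic is not such a set.

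We show here that an inequality survives. The shortest path for the flat geometry *is* independent of the random geometry, and in that geometry it cannot beat the geodesic. This gives an explicit bound on the flat lattice.

### 1.2. Previously known bounds

Consider critical site percolation on the triangular lattice, and let $S_N$ be the length of the shortest open crossing of a box of side $N$, given that one exists. Aizenman and Burchard [8] proved that $S_N\ge N^{1+\epsilon}$ with high probability, for some small $\epsilon>0$. The lowest crossing gives the upper exponent $4/3$ [9], which Damron, Hanson and Sosoe [10] improved to $4/3-\epsilon$. Simulations give $1.13077(2)$ [11].

More recently, Miller and Yuan [12] constructed the geodesic metric on the $\mathrm{CLE}_\kappa$ gasket. Đanković, Markering, Miller and Yuan [13] identified it, for $\kappa=6$, as the scaling limit of the chemical distance. These works do not evaluate the exponent, and to our knowledge no explicit lower bound above $1$ was known.

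Several ideas used below come from elsewhere. Miller, Sheffield and Werner [14] described the exploration of $\mathrm{CLE}_\kappa$ on Liouville quantum gravity, and pointed out that it mirrors the peeling of maps with large faces [15, 16]. Curien, Miermont and Riera [17] used the cactus bound and local minima of the labels to separate points in the scaling limit of these maps. Testing a weighted distance on a path independent of the field is a familiar device in Liouville first passage percolation [18].

### 1.3. Overview of the paper

Our main result is the following.

• **Theorem 1 (chemical distance):** *Consider critical site percolation on the triangular lattice. For every $\eta>0$ there is $c>0$ such that, for all large $N$, the following holds with probability at least $1-\exp(-N^c)$. Every open path in $[-N,N]^2$ of diameter at least $N$ contains at least $N^{17/16-\eta}$ sites.*

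The error is stretched exponential, so the bound also holds conditionally on a crossing, or on the connection of two points at distance $N$.

Theorem 1 comes from a statement valid for all $\kappa\in(4,8)$. Consider the outermost loops of a $\mathrm{CLE}_\kappa$ in the unit disk $\mathbb D$, oriented counterclockwise. An *arc* is the restriction of a loop to a closed parameter interval, possibly a single point. A *contact* is a point of $\mathbb D$ visited exactly twice by the loops, in one of two ways:

- it is visited by two different loops;
- it splits one loop into two closed curves, one of which has winding number $\le0$ around every point not on it. We then call it an *outer* double point.

In percolation, contacts are the open bottlenecks between closed clusters. A *chain* is a finite sequence of arcs, each traversed in either direction. Each arc must start at the parameter where the previous one ends or, if that end is a contact, possibly at its other visit. We set
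$$d=\frac12+\frac{3\kappa}{32},\tag{1.1}$$
so that $d=17/16$ for $\kappa=6$.

• **Theorem 2 (chains of arcs):** *Almost surely, for every compact $K\subset\mathbb D$ and all $\epsilon,\eta>0$, the following holds for all small enough $r$. If a chain in $K$ is made of arcs of diameter at most $r$, and its arcs contain four points of one loop at mutual distances at least $\epsilon$, then it has more than $r^{-d+\eta}$ arcs.*

The value (1.1) arises as follows. Let $\mu$ be the quantum area measure with parameter $\gamma^2=16/\kappa$. We construct a *label* $Z$ on the loops, which is a scaling limit of the distance to a marked vertex in the gasket. It is continuous along chains, and along an arc contained in a ball $B$ it varies by at most about $\mu(B)^{1/\gamma^2}$. For a ball of radius $r$, the mean of this quantity is of order $r^d$. A chain chosen without looking at the field thus needs about $r^{-d}$ arcs in order for the label to vary.

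In Section 2 we explore maps with large faces and construct the label. In Section 3 we place it on the loop ensemble and show that it does vary along chains. Section 4 proves Theorem 2. In Section 5 we turn open paths into chains and iterate over scales to obtain Theorem 1. Section 6 contains concluding remarks, and Appendix A proves the convergence of the exploration.

## 2. Bipartite maps with large faces: exploration and labels

Throughout the paper, $\kappa\in(4,8)$ is fixed and
$$\theta=\frac4\kappa,\qquad a=1+\theta,\qquad n=2\sin\pi(a-3/2)=-2\cos\pi\theta,\qquad\gamma^2=4\theta.\tag{2.1}$$
Thus $a$ is the exponent of the dense $O(n)$ model. Percolation corresponds to $a=5/3$ and $n=1$. Constants $c,C$ may change from line to line.

### 2.1. Reminders

Give a weight $g_k$ to each internal face of degree $2k$. Let $F_p$ be the total weight of bipartite maps with a boundary of length $2p$, and let $M_p$ be the corresponding random map. By [5, Section 3],
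$$F_p=\binom{2p}{p}\int_0^1R(u)^p\,du,\qquad u=R(u)-\sum_{k\ge1}g_k\binom{2k-1}{k}R(u)^k,\tag{2.2}$$
and the weights may be chosen so that, with $A=4R(1)$ and some $c_0>0$,
$$g_k\sim c_0A^{1-k}k^{-a},\qquad F_k\sim\frac{c_0}{n}A^{k+1}k^{-a}.\tag{2.3}$$
We fix one such sequence.

At fixed $u$, we have $\partial R/\partial g_k=\binom{2k-1}{k}R^kR'(u)$. The mean number of internal faces of degree $2k$ in $M_p$ is therefore
$$\frac{g_k}{F_p}\frac{\partial F_p}{\partial g_k}=\frac{g_k}{F_p}\binom{2p}{p}\binom{2k-1}{k}\frac{p\,R(1)^{p+k}}{p+k}\le Cp^{a-1/2}k^{-a-1/2}.$$
We measure lengths along faces in units of $2p$ edges. Summing over $k$ gives
$$\mathbb E\,\#\{\text{internal faces of length}\ge s\}\le Cs^{-(a-1/2)}.\tag{2.4}$$

### 2.2. The exploration

We explore $M_p$ by Tutte's decomposition. An unexplored piece is a map with an oriented boundary, of length $2q$ say, and a distinguished boundary edge called the *tip*. We reveal what lies on the other side of the tip.

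- With probability $g_kF_{q+k-1}/F_q$, it is a new face of degree $2k$. Its other sides join the boundary, and the tip moves to the next edge of the old boundary.
- With probability $F_jF_{q-1-j}/F_q$, the tip is glued to the boundary edge $2j+1$ steps ahead. The piece splits into two pieces of perimeters $2j$ and $2(q-1-j)$. In each, the new tip is the edge following the cut.

The unexplored pieces remain independent Boltzmann maps.

The continuous counterpart is a branching process of *cells*. A cell is an oriented circle of length $P$ with a marked point, again called the tip. We start from the *root circle*, of length $1$. Two kinds of *events* occur.

**(i)** At rate $n\,s^{-a}\big(P/(P+s)\big)^a\,ds$, for $s>0$, a new circle of length $s$ is created. It is cut open at a point and inserted just behind the tip. The pair formed by the tip and the cut point is an *attachment*, of size $s$.

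**(ii)** At rate $\big(s(P-s)/P\big)^{-a}\,ds$, for $0<s<P$, the tip is joined to the point at distance $s$ ahead. This pair is a *chord*, of size $\min(s,P-s)$. The cell splits into cells of lengths $s$ and $P-s$, each with its tip at the chord.

Since $\theta<1$, the sizes are locally summable, and there is no other motion. We organize the process into *runs*. A run follows the longer cell at each chord, and stops when the total size of its events exceeds a quarter of its initial length. Every cell that it cuts off, and the cell left at its end, then starts a run of its own. We organize the discrete exploration in the same way.

Let $X$ be the disjoint union of the root circle and of all created circles. Almost surely, each event is a pair of points of $X$ (see Appendix A). The circle carrying the tip at an attachment is the *parent* of the new circle. During a run, events occur while the tip is on the initial cell. Each run therefore adds at most one generation, and every circle has finitely many ancestors.

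• **Convergence of the exploration:** *Index the events of each run by decreasing size. As $p\to\infty$, the lengths of the faces discovered in $M_p$, and the positions on these faces of the two sides of each event, converge in finite-dimensional distributions to those of the continuous process.*

This follows from (2.3), as shown in Appendix A.

### 2.3. The label

A *route* is a finite sequence of arcs of $X$, each starting where the previous one ends or at the other end of an event located there. Routes are limits of paths in $M_p$ that follow the boundaries of faces.

• **Label properties:** *The lengths $\ell_i$ of the circles satisfy $\sum_i\ell_i^2<\infty$ almost surely. The continuous exploration can be coupled with a function $Z:X\to\mathbb R$ such that, almost surely:*

*(Z1) for every $\beta<1/2$ there is $H<\infty$ such that $Z$ oscillates by at most $Hs^\beta$ on every arc of length $s$, on every circle;*

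*(Z2) on each circle, no two local minima of $Z$ have the same value;*

*(Z3) $Z$ has the same value at the two ends of each event;*

*(Z4) if a route joins two points of one circle and $Z\ge t$ on this route, then $Z\ge t$ on one of the two arcs between these points.*

To prove this, choose a uniform vertex $v$ of $M_p$. Label each vertex by its graph distance to $v$, shifted so that the root has label $0$ and divided by $\sqrt{2p}$. Rank the faces by decreasing degree, with the external face included and ties broken at random. Mark a uniform corner in each face.

Condition on the degrees. Euler's relation then fixes the number of vertices, so the pointed map is uniform among those with these degrees. By the mobile bijection [7], such a map is coded by a plane tree together with a free choice, for each face of degree $2k$, of a bridge of $2k$ steps $\pm1$. This bridge records the variation of the distance to $v$ around the face. The bridges are thus independent and uniform.

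By (2.4), the ranked lengths are tight. Since $a-1/2<2$, every subsequential limit is square summable. Jointly with the lengths, the rescaled bridges converge to conditionally independent Brownian bridges of the corresponding durations.

We extract a subsequence along which these objects converge jointly with the exploration, the rank of each explored face and the position of its marked corner. By Skorokhod's theorem we may assume almost sure convergence. The two ends of a discrete event are the two sides of one edge, and each circle has finitely many ancestors. Hence the labels converge uniformly on each circle, to a function $Z$ satisfying (Z3).

On each circle, $Z$ is one of the above Brownian bridges up to a rotation and an additive constant. This gives (Z2). The $\beta$-Hölder constant of a bridge of duration $\ell_i$ is $H_i\ell_i^{1/2-\beta}$, where the $H_i$ have a common law with all moments finite. For $m(1/2-\beta)\ge2$, the sum $\sum_i(H_i\ell_i^{1/2-\beta})^m$ has finite mean given the lengths. This gives (Z1).

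Finally, (Z4) is the limit of the usual cactus bound. Suppose that a path in $M_p$ with labels $\ge t$ joins two corners of a face, and that both arcs between them contain a corner with label $<t$. Following geodesics to $v$, we join the last two corners by a path with labels $<t$. We obtain vertex-disjoint paths between interlaced pairs of corners of one face, which planarity forbids.

## 3. The label on the conformal loop ensemble

In this Section, we identify the circles of $X$ with the loops of a $\mathrm{CLE}_\kappa$ and study the label along chains.

### 3.1. Exploration of a generalized quantum disk

We recall the setting of [14, 19]. Take an excursion of duration $\ell$ of a stable process of index $1/\theta$ with only positive jumps. It codes a looptree [20], in which each jump $\Delta$ corresponds to a cycle of length $\Delta$. Fill each cycle with an independent $\gamma$-quantum disk of boundary length $\Delta$, called a *bead*. Its area is distributed as $\Delta^2$ times a fixed positive random variable.

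The resulting surface is a *generalized quantum disk* of length $\ell$. Its boundary is parametrized by the time of the excursion. Two distinct times mapped to the same point of the looptree form a *pinch pair*.

Take such a disk of length $1$, with a tip chosen uniformly on its boundary, and draw an independent $\mathrm{CLE}_\kappa$ in each bead. Move the tip along the boundaries of the beads, with two rules:

- When the tip first meets a loop, remove the interior of the loop. Its outer side becomes part of the boundary behind the tip.
- When the tip reaches a pinch point separating two pieces of positive boundary length, cut there and continue in both pieces.

We use the following theorem of Miller, Sheffield and Werner. It is [14, Theorem 5.1] in the case where the interface follows the boundary, with the two sides of the t-tip recorded separately as in Section 5 of that paper, and iterated in the pieces cut out.

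• **Exploration of the loop ensemble:** *The unexplored pieces are independent generalized quantum disks, given their lengths, and carry independent loop ensembles. Up to a time change, their boundaries evolve as the cells of Section 2.2. Every outermost loop is discovered. Given the exploration data, the interiors of the loops are independent generalized quantum disks. The boundary parametrization of each of them is the one by the corresponding circle.*

We thus obtain a map $\phi$ from $X$ to the surface. It parametrizes the boundary and the loops, and it agrees at the two ends of each event. We sample $Z$ from its conditional law given the exploration data.

We need two geometric features of this construction.

**(G1)** When a loop is removed, the points where it touches the boundary of its bead, apart from its attachment, become pinch points of the new cell. So do its outer double points. Indeed, a double point of the loop is a pinch point of the surface on one of its two sides [19]. If it is a pinch point of the interior, both closed curves wind positively around some bead of the interior, so it is not outer.

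**(G2)** Every pinch pair of a cell is a chord or a limit of chords with both ends on the boundary of that cell. To see this, explore towards a point beyond the pinch point. The tip runs along one side of each bead on the spine leading to this point. On reaching the far end of a bead it cuts off the other side, so this end is a chord. In a stable looptree, every pinch point of the spine is such an end or a limit of such ends.

We now single out the bead of largest boundary length. We map it conformally onto $\mathbb D$, in a way that does not depend on the loops. It carries a field $h$ with area measure $\mu$, and a $\mathrm{CLE}_\kappa$ in $\mathbb D$ that is *independent of $h$*. Only finitely many loops have diameter above any given positive number [21]. It suffices to prove Theorem 2 for this ensemble.

### 3.2. The label at a contact

• **Contact property:** *Let $x,y\in X$ be the two visits to a contact. There are routes from $x$ to $y$ on which the oscillation of $Z$ is arbitrarily small.*

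Let $g$ be the circle containing $y$, and let $\mathcal C$ be the cell obtained just after the discovery of $g$. If $(x,y)$ is an attachment there is nothing to prove, so we exclude this case.

Suppose first that $x\in g$. By (G1) and (G2), there are chords $(x_k,y_k)$ converging to $(x,y)$ on $g$. The route from $x$ to $x_k$, across the chord, and from $y_k$ to $y$ has small oscillation by (Z1).

Suppose now that $x$ lies on another circle. Exchanging $x$ and $y$ if necessary, we may assume that this circle is not discovered inside $\mathcal C$. Its loop then does not enter the bead in which $g$ was lying, so the contact is on the boundary of that bead. By (G1) and (G2), there are chords $(x_k,y_k)$ with $y_k\to y$ on $g$, and with $x_k$ on circles created before $g$ along the branch leading to $\mathcal C$. These circles have a bounded number of ancestors.

Follow the line of ancestors of $x_k$, starting from the root circle. After extracting a subsequence, it begins with a part independent of $k$, ending with a circle $f\ne g$. It continues with a bounded number of circles, possibly none, which are different for different $k$. We may also assume that the point where the line leaves $f$, or $x_k$ itself if $x_k\in f$, converges to some $x'\in f$.

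The circles of the second part have lengths tending to $0$, and their images have diameters tending to $0$. Hence $x'$ is joined to $x_k$ by a route with a bounded number of arcs, all of lengths tending to $0$, and
$$\phi(x')=\lim\phi(x_k)=\lim\phi(y_k)=\phi(y).$$
The contact lies in $\mathbb D$ and is visited exactly twice, so $x'=x$. We complete the route through the chord and conclude by (Z1).

In particular $Z(x)=Z(y)$. This has two consequences:

- the oscillation of $Z$ on a chain is at most the sum of its oscillations on the arcs;
- (Z4) holds for chains as well as for routes.

### 3.3. The label varies along chains

• **Non-degeneracy:** *Almost surely, for every $\epsilon>0$ there is $\omega>0$ such that $Z$ oscillates by at least $\omega$ on every chain containing four points of one loop at mutual distances at least $\epsilon$.*

Suppose that there are such chains with oscillations tending to $0$. Only finitely many loops have diameter at least $\epsilon$. Along a subsequence, the loop is therefore fixed, and the four parameters converge to four distinct points of its circle. These points have a common label $t$.

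Apply (Z4) and pass to the limit. For any two of the four points, $Z\ge t$ on one of the two arcs between them. The four points cut the circle into four arcs. If $Z$ took a value below $t$ on two of these arcs, a pair of points separating them would violate the previous statement.

Hence $Z\ge t$ on three consecutive arcs. The two points interior to their union are local minima with the same value, which contradicts (Z2).

## 4. From labels to Euclidean lengths

### 4.1. Lengths and areas

• **Length–area inequality:** *For every $b>2\theta$ there is almost surely $c>0$ such that every ball $B\subset\mathbb D$ containing the image of an arc of length $s$ satisfies $\mu(B)\ge cs^b$.*

Write $b=2\theta(1+\sigma)$ and condition on the exploration data. Give each circle an independent uniform origin. For dyadic $s$, cut each circle of length at least $s$ into equal *pieces* of length between $s/4$ and $s/2$, starting from its origin. There are at most $4s^{-2}\sum_i\ell_i^2$ pieces, and every arc of length at least $s$ contains one.

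Each piece contains $\lfloor s^{-\sigma}/4\rfloor$ disjoint blocks of length $t=s^{1+\sigma}$. Consider the process coding the interior of the loop. Call a block *good* if this process has a jump in the block such that:

- the process returns to its pre-jump level within the block;
- the corresponding bead has area at least $t^{2\theta}=s^b$.

For the unconditioned stable process, blocks are good independently. By scaling, the probability of being good is positive and does not depend on $t$.

Seen from a uniform origin, the increments of the excursion form a stable bridge [22]. On an interval of at most half its duration, this bridge has a density bounded by a constant with respect to the unconditioned process. A piece therefore has no good block with probability at most $C\exp(-cs^{-\sigma})$. By the Borel–Cantelli lemma, for all small dyadic $s$ every piece has a good block.

The boundary of the bead of a good block lies in the image of that block. Any ball containing this image contains the bead. This proves the inequality for short arcs. Lengths are bounded, so it extends to all arcs after decreasing $c$.

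Combining this with (Z1), and letting $\beta\uparrow1/2$ and $b\downarrow2\theta$, we obtain the following. For every $\lambda\in(0,1/\gamma^2)$ there is almost surely $C<\infty$ such that
$$\operatorname{osc}_IZ\le C\mu(B)^\lambda\qquad\text{for every arc }I\text{ and every ball }B\subset\mathbb D\text{ with }\phi(I)\subset B.\tag{4.1}$$

### 4.2. Averaging over the field

Let $\mu_0$ be the area measure of a Gaussian free field. For $\lambda\in(0,1)$ and balls of radius $r$ in a fixed compact set, we have [23]
$$\mathbb E\,\mu_0(B)^\lambda\le Cr^{\zeta(\lambda)},\qquad\zeta(\lambda)=\Big(2+\frac{\gamma^2}{2}\Big)\lambda-\frac{\gamma^2}{2}\lambda^2.\tag{4.2}$$
The relevant value is
$$\zeta(1/\gamma^2)=\frac12+\frac{3}{2\gamma^2}=\frac12+\frac{3\kappa}{32}=d.\tag{4.3}$$

We now prove Theorem 2. It is enough to treat fixed $K,\epsilon,\eta$ and dyadic $r$. Choose $\lambda<1/\gamma^2$ with $\zeta(\lambda)>d-\eta/2$.

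Suppose that, for each small dyadic $r$, we are given a deterministic list of at most $r^{-d+\eta}$ balls $B_{r,j}$ of radius $2r$ meeting $K$. By (4.2), the sum $\sum_j\mu_0(B_{r,j})^\lambda$ has mean $O(r^{\eta/2})$, so it tends to $0$ almost surely. On compact subsets of $\mathbb D$, the law of $h$ is absolutely continuous with respect to that of a Gaussian free field plus a random continuous function [19]. Hence
$$\sum_j\mu(B_{r,j})^\lambda\longrightarrow0\qquad\text{almost surely}.\tag{4.4}$$
Since the loops are independent of $h$, this remains true if the lists are functions of the loops.

Call a chain *short* at scale $r$ if it satisfies the hypotheses of Theorem 2 and has at most $r^{-d+\eta}$ arcs. Each of its arcs lies in a ball of radius $2r$ centered on the grid $r\mathbb Z^2$. Among the finitely many possible lists of such balls, take the first one for which some short chain has its $j$-th arc in the $j$-th ball, for every $j$. If there is no short chain, take the empty list. This choice depends only on the loops.

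Whenever a short chain exists, non-degeneracy and (4.1) give
$$0<\omega\le C\sum_j\mu(B_{r,j})^\lambda.$$
By (4.4), this happens for only finitely many dyadic $r$. This proves Theorem 2.

## 5. Critical percolation

From now on $\kappa=6$ and $d=17/16$. We view sites as hexagons, on a lattice of mesh $\delta$, and we take paths to be self-avoiding.

### 5.1. Reminders

We use planar duality, Menger's theorem and the following three facts.

**(P1)** The number of disjoint open crossings of an annulus of fixed shape has an exponential tail, uniformly in $\delta$. This follows from the Russo–Seymour–Welsh and BK inequalities [24].

**(P2)** Consider the event that an annulus of radii $\rho'<\rho$ is crossed by six disjoint monochromatic paths, not all of the same color. As $\delta\to0$, its probability is at most $C(\rho'/\rho)^{5/2}$. Indeed, the six-arm exponent is $35/12$ for every such color sequence [24, 25]. By a union bound, for fixed $\rho$ and small $\rho'$, with high probability this event occurs around no center in $\mathbb D$.

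**(P3)** Declare the boundary of $\mathbb D$ open. The interfaces between its open cluster and the adjacent closed clusters converge in law to the outermost loops of $\mathrm{CLE}_6$. The convergence is uniform up to reparametrization, jointly for all macroscopic loops. In the limit, no point is visited three times [26].

### 5.2. Open paths are pinched

• **Pinching property:** *For every $\epsilon_0>0$ there is $\epsilon>0$ such that, for small $\delta$, the following holds with probability at least $1-\epsilon_0$. Every open path from $B(0,1/8)$ to the outside of $B(0,3/4)$ contains four sites, at mutual distances at least $\epsilon$, that are adjacent to one closed cluster.*

By (P1) and Menger's theorem, we may fix $k$ so that the following holds with probability at least $1-\epsilon_0/2$. There is a set $Y$ of at most $k$ sites, in the annulus of radii $1/4$ and $1/2$, that meets every open crossing of this annulus.

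Put $J=10k^2+9$. By (P2), we may choose radii $1/100=\rho_0>\dots>\rho_J$, with $\rho_{j+1}\le\rho_j/10$, so that the following holds with probability at least $1-\epsilon_0/2$. No annulus with consecutive radii $\rho_{j+1},\rho_j$ and center in $\mathbb D$ has six arms as in (P2). We work on these two events and set $\epsilon=\rho_J$.

There are at most $k^2$ distances between sites of $Y$. Hence, for some $j$, none of them lies in $[\rho_{j+9},\rho_j]$. The set $Y$ is then covered by balls $B(z_i,\rho_{j+9})$ such that the larger balls $B(z_i,\rho_{j+1})$ are disjoint. Let $\mathcal A_i$ be the annulus with center $z_i$ and radii $\rho_{j+8},\rho_{j+1}$.

Let $W$ be an open path as in the statement. Consider an excursion of $W$ inside $B(z_i,\rho_{j+1})$ that reaches the inner boundary of $\mathcal A_i$. Its first and last crossings of $\mathcal A_i$ cut this annulus into two sectors. If one sector has no closed crossing, duality gives an open path in $\mathcal A_i$ joining the two crossings. The excursion can then be rerouted to avoid the inner ball.

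If every such excursion could be rerouted, we would obtain an open crossing avoiding $Y$. So, for some excursion, both sectors contain a closed crossing. These two closed arms cut $\mathcal A_i$ into two new sectors $\Sigma_1,\Sigma_2$, each crossed by $W$.

Consider the four sub-annuli of radii $(\rho_{j+2l},\rho_{j+2l-1})$, for $l=1,\dots,4$. Fix one of them. It cannot have two disjoint open crossings in each of $\Sigma_1$ and $\Sigma_2$, since with the closed arms this would make six arms. By Menger's theorem, it contains a site $w$ that meets every open crossing of one of the two sectors. In particular $w\in W$.

If we close $w$, duality gives a closed path across that sector, joining the two closed arms. This path must use $w$. Hence $w$ is adjacent to the closed cluster of each arm. The four sub-annuli provide the four required sites.

### 5.3. From open paths to chains

Tile the plane by squares of side $r$. Let $E_{r,\delta}$ be the event that some open path from $B(0,1/8)$ to the outside of $\mathbb D$ meets at most $r^{-d+\eta}$ squares.

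• **One-step estimate:** *For every $\eta>0$,*
$$\lim_{r\to0}\ \limsup_{\delta\to0}\ \mathbb P(E_{r,\delta})=0.\tag{5.1}$$

Fix $\epsilon_0$ and the corresponding $\epsilon$. For a square $Q$, let $3Q$ be the concentric square of side $3r$. By (P1) and Menger's theorem, the following holds with probability tending to $1$ as $r\to0$, uniformly for small $\delta$. For every $Q$ meeting $\mathbb D$, there is a set $Y_Q$ of at most $\log^2(1/r)$ sites that meets every open path from $Q$ to the outside of $3Q$.

Assume that this event, the pinching property and $E_{r,\delta}$ all hold. Let $W$ be the given path, stopped when it first leaves $B(0,3/4)$. It belongs to the open cluster of the boundary. Let $f$ be a closed cluster adjacent to four $\epsilon$-separated sites of $W$. Let $Y$ be the union of the sets $Y_Q$ over the squares met by $W$, so that
$$|Y|\le r^{-d+\eta}\log^2(1/r).$$

*The discrete chain.* Call *fragments* the connected components of the set of open sites not in $Y$. A fragment that meets $W$ meets one of these squares $Q$. It is therefore contained in $3Q$ and has diameter at most $5r$. Let $\widehat W$ be the union of $W$ and of all fragments meeting it. This is a connected set of open hexagons.

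The cluster $f$ lies in a single component of the complement of $\widehat W$. The boundary between $\widehat W$ and this component is a simple closed curve $\Gamma$ on the hexagonal lattice. It contains all edges between $W$ and $f$.

At most $6|Y|$ edges of $\Gamma$ border a hexagon of $Y$. Every other edge separates a fragment from a closed hexagon. A maximal sequence of such edges is an arc of one of the interfaces in (P3), and it runs along a single fragment. Thus $\Gamma$ splits into at most $12|Y|$ pieces. Each piece is either a single edge or an interface arc of diameter at most $5r$.

*The limit.* Keep $r$ fixed, and let $\delta\to0$ along a sequence realizing the upper limit in (5.1). Couple the configurations so that the convergence in (P3) is almost sure. Suppose that the three events above hold for infinitely many $\delta$.

The number of pieces is bounded, so we may extract a subsequence along which each piece converges. Keep the pieces that lie on interfaces of non-vanishing diameter. They converge to arcs of $\mathrm{CLE}_6$ loops, and they include the four points on the limit of the interface of $f$. All other pieces shrink to points.

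Let $x,y$ be the limiting endpoints of two consecutive kept pieces. They have the same position in the plane. If they are different visits, then by (P3) they are the only two visits to this point. If they lie on different loops, they form a contact.

Suppose that they lie on the same loop. In the discrete picture, the two endpoints are joined by a simple curve of vanishing diameter inside $\widehat W$, hence outside the interface. Together with one of the two sub-arcs of the interface, this curve bounds a domain exterior to the interface. The resulting closed curve has winding number $0$ or $-1$ around every point. This property passes to the limit, so $(x,y)$ is an outer double point.

We have obtained a chain in $\overline{B(0,4/5)}$ that contains four $\epsilon$-separated points of one loop. It has at most $12r^{-d+\eta}\log^2(1/r)$ arcs, each of diameter at most $5r$. By Theorem 2, applied with $\eta/2$, the probability that such a chain exists tends to $0$ with $r$. The left side of (5.1) is thus at most $\epsilon_0$, which was arbitrary.

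### 5.4. Iteration over scales

We return to mesh $1$. Call a site $x$ *$(\rho,L)$-bad* if some open path with fewer than $L$ sites joins $B(x,\rho/8)$ to the outside of $B(x,\rho)$. This event depends only on the sites in $B(x,\rho+1)$. Define $q>0$ by $30(4q)^{1/800}=e^{-1}$.

• **Coarse-graining property:** *Suppose that $\rho$ is large and that a site is $(\rho,L)$-bad with probability at most $q$. Consider a region made of $T$ squares of a grid of side $\rho/8$. With probability at least $1-Te^{-m}$, every open path in this region that has diameter above $2\rho+2$ and meets at least $m$ squares has at least $mL/800$ sites.*

Associate with each square a site nearest to its center, and call the square bad if this site is. The squares met by the path contain a connected set of exactly $m$ squares, with diagonal adjacency allowed. There are at most $T\,30^m$ such sets.

In each such set, fix a subfamily of at least $m/400$ squares whose coordinates agree modulo $20$. The associated balls of radius $\rho+1$ are disjoint, so these squares are bad independently. At least half of them are bad with probability at most $(4q)^{m/800}$. A union bound gives the error $Te^{-m}$.

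Outside this event, at least $m/800$ squares of the subfamily are not bad. The path goes from each of them to the outside of the associated ball of radius $\rho$, and uses at least $L$ sites to do so. These portions are disjoint, which proves the property.

Now fix a small $\eta>0$, and put $m=\lceil r^{-d+\eta}\rceil$. Choose $r<1/100$ so small that the upper limit in (5.1) is below $q/2$, that $9r^{-2}e^{-m}\le q/2$, and that
$$\frac{\log(m/800)}{\log(1/(8r))}\ge d-2\eta.$$
For a large $N_0$, set
$$N_k=N_0(8r)^{-k},\qquad L_k=(m/800)^k\ge(N_k/N_0)^{d-2\eta}.$$

We claim that a site is $(N_k,L_k)$-bad with probability at most $q$. For $k=0$ this probability is zero. Assume the claim for $k$, and apply (5.1) at mesh $1/N_{k+1}$. With probability at least $1-q/2$, every open path from $B(x,N_{k+1}/8)$ to the outside of $B(x,N_{k+1})$ meets at least $m$ squares of side $rN_{k+1}=N_k/8$. By coarse-graining, outside a further event of probability at most $q/2$, every such path has at least $L_{k+1}$ sites. This proves the claim.

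Finally, given a large $N$, choose $k$ with $N_k\le N^{1-\eta}<N_{k+1}$. A path of diameter at least $N$ meets at least $N^\eta$ squares of side $N_k/8$. We apply coarse-graining once more. With probability at least $1-CN^2e^{-N^\eta}$, every such open path in $[-N,N]^2$ has at least
$$L_k\ge cN^{(1-\eta)(d-2\eta)}$$
sites. Since $\eta$ is arbitrary, this proves Theorem 1.

## 6. Conclusion

The gasket decomposition makes the intrinsic distances of critical clusters exactly accessible on random maps. We have shown that this information constrains the flat lattice: the chemical distance exponent of critical percolation is at least $17/16=1.0625$. This covers nearly half of the gap between the trivial bound $1$ and the numerical value.

We have not determined the exponent, and the method gives no upper bound. The inequality comes from comparing the flat geodesic with the geodesic of the random geometry, and there is no reason for these two paths to agree when $\kappa<8$. In a tree they do agree. Accordingly, (1.1) tends as $\kappa\to8$ to the exact exponent $5/4$ of the uniform spanning tree [27].

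The bound exceeds $1$ precisely when $\kappa>16/3$, that is, for dense loop weights $n<\sqrt2$. For $\kappa\ne6$ we have stated it in terms of chains of arcs, and we have not proved its transfer to a lattice model or to the metric of [12].

## Appendix A. Convergence of the exploration

**The continuous run.** Consider a run of initial length $P_0$. Before its last event, the current length $P$ stays between $3P_0/4$ and $5P_0/4$. There are three types of events: attachments, chords with the shorter piece ahead, and chords with the shorter piece behind. In terms of the size $s$, their intensities are
$$ns^{-a}\Big(\frac{P}{P+s}\Big)^a,\qquad s^{-a}\Big(\frac{P}{P-s}\Big)^a\mathbf 1_{s<P/2},\qquad s^{-a}\Big(\frac{P}{P-s}\Big)^a\mathbf 1_{s<P/2}.\tag{A.1}$$
Each is a multiple of $s^{-a}(1+O(s))$ near $0$. The run is therefore absolutely continuous with respect to three independent $\theta$-stable subordinators, stopped by the same rule. In particular, the sizes are distinct and the stopping threshold is crossed strictly, by a jump.

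The evolution has finite variation and no drift. The length of a cell is thus the sum of the lengths of the surviving portions of the initial cell and of the inserted circles. By induction over runs, every cell is a countable union of open arcs of $X$, up to a set of zero length.

The displacement of the tip along the initial cell is the sum of the sizes of the events of the second type. At a fixed time, its law charges no set of zero length. By the compensation formula, almost surely no event occurs while the tip is outside the open arcs. Given the past, the far end of a chord has a density. Both ends of each event are therefore well-defined points of $X$, and those lying on previously created circles are interior to these arcs.

**The discrete run.** Let the current half-perimeter be $q\sim Pp$, and let $j\sim sp$. By (2.3),
$$\frac{g_jF_{q+j-1}}{F_q}\sim c_0j^{-a}\Big(\frac{P}{P+s}\Big)^a,\qquad\frac{F_jF_{q-1-j}}{F_q}\sim\frac{c_0}{n}j^{-a}\Big(\frac{P}{P-s}\Big)^a.\tag{A.2}$$
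These asymptotics are locally uniform. If one unit of time consists of $np^\theta/c_0$ steps, the rates converge to (A.1).

Moreover, an event of size $j$ edges has probability at most $C(1+j)^{-a}$. Per unit of time, the events of rescaled size below $\sigma$ thus have total rescaled size $O(\sigma^{1-\theta})+o(1)$ in mean. This includes the edge removed at each step.

It follows that the times, types and sizes of the events converge, together with their partial sums and the stopping time. Positions on the initial cell and on the inserted faces are determined by these partial sums and their running minima, so they converge too. Since the ends of events are interior to arcs, they converge as points of $X$.

The pieces produced by the run are independent Boltzmann maps whose rescaled perimeters converge. Induction over runs completes the proof.
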